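\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{Theo}{Theorem}
\newtheorem{Lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[The linear independence of $q$-zeta values]
{The linear independence of $1$, $\zeta_q(2)$, $\zeta_q(3)$ and $\zeta_q(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $b$ be an integer with $|b|\geq 2$, put $q=1/b$, and let
$\zeta_q(s)=\sum_{m\geq 1}\sigma_{s-1}(m)q^m$. We show that $1$,
$\zeta_q(2)$, $\zeta_q(3)$ and $\zeta_q(4)$ are linearly independent
over $\Q$, and we obtain a measure of linear independence whose exponent
does not depend on $b$.
\end{abstract}
\maketitle

MSC-Index: 11J72, 11J82, 11A25

For $|q|<1$ and an integer $s\geq 1$, the $q$-zeta value of weight $s$ is
\[
\zeta_q(s)=\sum_{m\geq 1}\sigma_{s-1}(m)q^m
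=\sum_{d\geq 1}\frac{d^{s-1}q^d}{1-q^d},
\qquad\text{where }\sigma_k(m)=\sum_{d|m}d^k.
\]
Suppose that $1/q$ is an integer. For $q>0$, Erd\H{o}s \cite{Erdos}
showed that $\zeta_q(1)$ is irrational, and Postelmans and Van Assche
\cite{PVA} showed that $1,\zeta_q(1),\zeta_q(2)$ are linearly independent
over $\Q$. The values of even weight are essentially Eisenstein series,
and $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ are algebraically independent by
Nesterenko's theorem \cite{Nes}. That theorem says nothing about odd
weights. There Jouhet and Mosaki \cite{JM}, refining work of
Krattenthaler, Rivoal and Zudilin \cite{KRZ}, showed that at least one of
$\zeta_q(3),\zeta_q(5),\zeta_q(7),\zeta_q(9)$ is irrational. Zudilin
\cite{Zu02} asked for a proof that the $q$-zeta values are linearly
independent, and he singled out independence over $\Q$ for integral
$1/q$. We settle this question for the weights $2$, $3$ and $4$.

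\begin{Theo}
Let $b$ be an integer with $|b|\geq 2$, and let $q=1/b$.
\begin{enumerate}
\item The numbers $1,\zeta_q(2),\zeta_q(3),\zeta_q(4)$ are linearly
independent over $\Q$.
\item There is a constant $C(b)>0$ such that for all integers
$c_0,\ldots,c_3$ with $H=\max|c_i|\geq 1$ we have
\[
|c_0+c_1\zeta_q(2)+c_2\zeta_q(3)+c_3\zeta_q(4)|\geq C(b)H^{-58}.
\]
\end{enumerate}
\end{Theo}

Thus $\zeta_q(3)$ is not a rational linear combination of $1$ and the
values $E_2=1-24\zeta_q(2)$, $E_4=1+240\zeta_q(4)$ of the Eisenstein
series. Moreover, every nonzero rational combination of
$\zeta_q(2),\zeta_q(3),\zeta_q(4)$ has irrationality exponent at most
$59$. We do not solve Zudilin's problem in full: our estimates are not
strong enough to add either $\zeta_q(1)$ or $\zeta_q(5)$ to the list.

A linear relation would make all tails of a certain series rational, and
from these tails we build a nonzero determinant which is too small for
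its denominator. Hankel determinants were applied to $q$-series by
B\'ezivin \cite{Bez} and by Zudilin \cite{Zu16}. Ours are $q$-analogues of
the kind used for ordinary zeta values by Fauzan \cite{Fau}, who proved
the irrationality of $\zeta(5)$, and by Lai \cite{Lai}, who proved the
linear independence of $1,\zeta(3),\zeta(4)$. Grouping the poles into
residue classes and exploiting the ranks of the polar parts is also the
way denominators are estimated in \cite{Lai}. For the nonvanishing we use
a zero estimate of Shidlovskii's type; a related selection of nonzero
minors occurs in the work of Davidson \cite{Dav}. The proof below does not
depend on the results of these papers.

\begin{proof}
It suffices to prove the second statement, and we may assume that
\[
P(d)=c_1d+c_2d^2+c_3d^3
\]
is not the zero polynomial. Implied constants depend at most on $b$. Put
\[
\rho(y)=\sum_{d\geq 1}P(d)y^d
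=c_1\frac{y}{(1-y)^2}+c_2\frac{y(1+y)}{(1-y)^3}
+c_3\frac{y(1+4y+y^2)}{(1-y)^4},
\]
and define
\[
\mu_0=0,\qquad \mu_d=\frac{P(d)q^d}{1-q^d}\quad(d\neq 0),\qquad
\lambda_j=-c_0-\sum_{m=1}^j\rho(q^m).
\]
The series $L(x)=\sum_{d\geq 0}\mu_dx^d$ converges for $|x|<|b|$. If
$\eta=c_0+L(1)$ denotes the linear form in the theorem, then
\begin{equation}
\label{eq:L}
L(x)-L(qx)=\rho(qx),\qquad \lambda_j=L(q^j)-\eta.
\end{equation}
On the space spanned by the functions $y^d$, $d\geq 0$, and
$(1-q^jy)^{-1}$, $j\geq 1$, define a linear functional $\Lambda$ by
\[
\Lambda(y^d)=\mu_d,\qquad \Lambda\Big(\frac{1}{1-q^jy}\Big)=\lambda_j.
\]
Let $n$ be an integer which is large in terms of $b$, and set
\[
h=7n,\qquad J=\{n+1,\ldots,8n\},\qquad
W(y)=\frac{y\prod_{j=1}^n(1-q^jy)^3}{\prod_{j\in J}(1-q^jy)}.
\]
Let $w_j$ be the value of $(1-q^jy)W(y)$ at $y=q^{-j}$. The polynomial
part $\Pi_r$ of $y^rW$ has coefficients in $\Z[q,q^{-1}]$ and degree at
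most $r+1-4n$, and partial fractions give
\begin{equation}
\label{eq:moments}
M_r:=\Lambda(y^rW)=\Lambda(\Pi_r)+\sum_{j\in J}\lambda_jw_jq^{-jr}.
\end{equation}
We shall work with the rational matrix
\[
\mathcal{M}=(M_{i+k})_{0\leq i<h+8,\ 0\leq k<h}.
\]
Its eight additional rows guarantee a nonzero minor.

\begin{Lem}
\label{lem:rank}
The matrix $\mathcal{M}$ has rank $h$.
\end{Lem}
\begin{proof}
Otherwise there is a polynomial $p\neq 0$ of degree less than $h$ with
$\Lambda(y^ipW)=0$ for $0\leq i<h+8$. Put
\[
B(y)=yp(y)\prod_{j=1}^n(1-q^jy)^3,\qquad B^*(x)=x^{10n}B(1/x).
\]
Both are polynomials of degree at most $10n$. Since $|J|=h$, our
assumption says that
\begin{equation}
\label{eq:kernel}
\Lambda(y^dB)=0\quad(0\leq d<8),\qquad
\Lambda\Big(\frac{B}{1-q^jy}\Big)=0\quad(j\in J).
\end{equation}
Write $B^*L=A+G$, where $A$ consists of the terms of degree less than
$10n$. Then $G(x)=\sum_{d\geq 0}\Lambda(y^dB)x^{10n+d}$, so $G$ vanishes
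at $0$ to order at least $10n+8$. The identity
\[
\frac{y^e}{1-xy}=x^{-e}\Big(\frac{1}{1-xy}-\sum_{0\leq d<e}x^dy^d\Big)
\]
turns the second set of equations in (\ref{eq:kernel}) into
$A(q^j)=\lambda_jB^*(q^j)$ for $j\in J$.

Now consider
\begin{align*}
K(x)&=G(x)B^*(qx)-G(qx)B^*(x)\\
&=\rho(qx)B^*(x)B^*(qx)-A(x)B^*(qx)+A(qx)B^*(x).
\end{align*}
Then $(1-qx)^4K(x)$ is a polynomial of degree at most $20n+3$. It vanishes
at $0$ to order at least $10n+8$. It vanishes at $q^j$ for $n<j<8n$,
because $\lambda_j-\lambda_{j+1}=\rho(q^{j+1})$. Finally, it vanishes to
order at least $3$ at $q^j$ for $1\leq j<n$, because both $B^*(x)$ and
$B^*(qx)$ do. These are
\[
(10n+8)+(7n-1)+3(n-1)=20n+4
\]
zeros, so $K=0$. Hence $G/B^*$ is invariant under $x\mapsto qx$. Being
meromorphic at $0$, it is constant, and so $L$ is a rational function.

By (\ref{eq:L}), $L$ then has a pole. If $x_1$ and $x_2$ are poles of $L$
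of least and of greatest modulus, then $x_1$ and $x_2/q$ are distinct
poles of $L(x)-L(qx)$. This is impossible, since $\rho(qx)$ has only one
pole.
\end{proof}

Fix a nonzero $h\times h$ minor $\Delta$ of $\mathcal{M}$. We show first
that $\Delta$ is very small if $\eta$ is.

\begin{Lem}
\label{lem:upper}
If $|\eta|\leq H|b|^{-135n^2}$, then
$|\Delta|\leq H^{7n}|b|^{-343n^3/12+O(n^2)}$.
\end{Lem}
\begin{proof}
The function $W$ is holomorphic and bounded on $|y|\leq 3/2$, uniformly in
$n$, so its Taylor coefficients at $0$ satisfy $W_d\ll(2/3)^d$. By
(\ref{eq:L}) and (\ref{eq:moments}),
\[
M_r=\sum_{d\geq 0}W_d\mu_{r+d}-\eta\sum_{j\in J}w_jq^{-jr}.
\]
Only indices $r\leq 14n+6$ occur in $\mathcal{M}$. The definition of $w_j$
gives
\[
|w_j|=|q|^{(j-n)^2/2-3nj+3n^2/2+O(n)}=|q|^{j^2/2-4nj+2n^2+O(n)}.
\]
As $j^2/2-18nj+2n^2\geq-110n^2$ for $j\in J$, the term containing $\eta$
is at most $H|q|^{25n^2+O(n)}$ in modulus. With $T=\lfloor h/4\rfloor$
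this is $O(H|q|^{Tr})$, because $Tr\leq\frac{49}{2}n^2+O(n)$. Inserting
\[
\mu_d=\sum_{m=1}^TP(d)q^{md}+O\big(Hd^3|q|^{Td}\big)\qquad(d\geq 0)
\]
into the other term, we obtain
\[
M_r=\sum_{m=1}^TP_m(r)q^{mr}+O\big(Hn^3|q|^{Tr}\big),
\]
where $P_m(r)=\sum_dW_dP(r+d)q^{md}$ is a polynomial in $r$ of degree at
most $3$ with coefficients $O(H)$.

Thus $\mathcal{M}$ is a sum of $T$ matrices of rank at most $4$ and a
remainder. By linearity in the rows, $\Delta$ is a sum of $(T+1)^h$
determinants, in each of which row $i$ is taken from one of these
summands. Put $m_i=m$ if it is taken from the $m$-th matrix, and $m_i=T$
if it is taken from the remainder. Such a determinant vanishes unless each
$m<T$ occurs at most four times among the $m_i$. In that case each of its
$h!$ terms is bounded by $(O(Hn^3))^h|q|^{\Sigma}$, where, for a bijection
$i\mapsto k_i$ from the rows to the columns,
\begin{align*}
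\Sigma=\sum_im_i(i+k_i)&=\sum_{m=0}^{T-1}\ \sum_{i:\,m_i>m}(i+k_i)\\
&\geq\sum_{m=0}^{T-1}(h-4m)(h-4m-1)=\frac{h^3}{12}+O(h^2).
\end{align*}
The total number of terms is $e^{O(n\log n)}$, and the lemma follows.
\end{proof}

To bound $|\Delta|$ from below, we keep $c_0,\ldots,c_3$ and the chosen
rows fixed, but regard $q$ as an indeterminate. Put $u=1/q$, and denote by
$\Phi_\ell$ the $\ell$-th cyclotomic polynomial. By (\ref{eq:moments}),
our minor becomes a rational function
\begin{equation}
\label{eq:ring}
\Delta(u)\in\Z\big[u,u^{-1},\Phi_1(u)^{-1},\ldots,\Phi_{10n+7}(u)^{-1}\big]
\end{equation}
with $\Delta(b)=\Delta$. The next three lemmas estimate its order at $u=0$
and at the roots of unity.

\begin{Lem}
\label{lem:zero}
The function $\Delta(u)$ vanishes at $u=0$ to order at least $210n^3$.
\end{Lem}
\begin{proof}
We work in $\Q((u))$. All $\mu_d$ lie in $\Z[[u]]$, and $\mu_{-d}$ is
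divisible by $u^d$ for $d\geq 1$. The expansion of $\rho$ at infinity is
$-\sum_{d\geq 1}P(-d)y^{-d}$. Hence the series
$\kappa=-c_0-\sum_{m\geq 1}\rho(q^m)$ converges in $\Z[[u]]$, and
\[
\lambda_j=\kappa-\sum_{d\geq 1}\mu_{-d}u^{jd}.
\]
At $y=\infty$ we have $(1-q^jy)^{-1}=-\sum_{d\geq 1}u^{jd}y^{-d}$. So if
$R$ lies in the domain of $\Lambda$ and has the expansion $\sum_dR_dy^d$
at infinity, then
\[
\Lambda(R)=\sum_dR_d\mu_d+\kappa\big(R(0)-R_0\big),
\]
as one checks on the functions $y^d$ and $(1-q^jy)^{-1}$. For $R=y^rW$ we
have $R(0)=0$ and
\[
R=\pm u^{30n^2+2n}\,y^{r+1-4n}\,
\frac{\prod_{j=1}^n(1-u^j/y)^3}{\prod_{j\in J}(1-u^j/y)},
\]
since $\sum_{j\in J}j-3\sum_{j=1}^nj=30n^2+2n$. Therefore every entry of
$\mathcal{M}$ is divisible by $u^{30n^2}$ in $\Z[[u]]$.
\end{proof}

Now let $\omega$ be a primitive $\ell$-th root of unity. Put
$q=\omega e^t$, and let $\ord$ denote the order in $\C((t))$. For
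$0\leq a<\ell$ set
\[
n_a=\#\{j\in J: j\equiv a\bmod\ell\},\qquad
E_a=3\,\#\{1\leq j\leq n: j\equiv a\bmod\ell\}-n_a.
\]
Then $\ord\mu_d\geq-1$, and for $j\in J$ with $j\equiv a\pmod\ell$ we have
\begin{equation}
\label{eq:orders}
\ord w_j=E_a+1,\qquad
\ord\lambda_j\geq\begin{cases}0,&j<\ell,\\-4,&j\geq\ell.\end{cases}
\end{equation}
We write $x_+=\max(x,0)$, and we let $[\,\cdot\,]$ be $1$ or $0$ according
as the enclosed condition holds or not.

\begin{Lem}
\label{lem:large}
For $2n<\ell\leq 10n+7$ we have $\ord\Delta(u)\geq-e_\ell$, where
\begin{align*}
e_\ell={}&4(8n+1-\ell)_+
-\sum_{a=1}^n\big(4[a+\ell\leq 8n]+3[a+2\ell\leq 8n]+3[a+3\ell\leq 8n]\big)\\
&+\min\big(7n,\ (8n+1-\ell)_++10n+8-\ell\big).
\end{align*}
\end{Lem}
\begin{proof}
By (\ref{eq:moments}) we have $\mathcal{M}=\mathcal{P}+UDV$, where
$\mathcal{P}=(\Lambda(\Pi_{i+k}))$, $U=(q^{-ij})_{i,j}$,
$V=(q^{-jk})_{j,k}$, and $D$ is diagonal with entries $\lambda_jw_j$,
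$j\in J$. The formulas of Laplace and Cauchy--Binet express $\Delta(u)$ as
a sum of terms
\begin{equation}
\label{eq:term}
\pm\det U'\cdot\det V'\cdot\det\mathcal{P}'\cdot\prod_{j\in S}\lambda_jw_j.
\end{equation}
Here $S\subseteq J$, the matrix $U'$ is a square submatrix of $U$ with
column set $S$, the matrix $V'$ is a square submatrix of $V$ with row set
$S$, and $\mathcal{P}'$ is a square submatrix of $\mathcal{P}$ of size
$h-|S|$.

Let $s_a$ be the number of $j\in S$ with $j\equiv a\pmod\ell$. Both
$\det U'$ and $\det V'$ are divisible in $\Z[u]$ by the Vandermonde
determinant of the $u^j$, $j\in S$, which has order
$\sum_a\binom{s_a}{2}$. The entries of $\mathcal{P}$ have at most simple
poles, and $\Lambda(\Pi_{i+k})$ has none unless $i+k+1-4n\geq\ell$. So at
most $10n+8-\ell$ rows of $\mathcal{P}$ contain a pole. In view of
(\ref{eq:orders}), the term (\ref{eq:term}) has a pole of order at most
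\begin{equation}
\label{eq:pole}
\sum_af_a+\min(h-|S|,\ 10n+8-\ell),
\end{equation}
where
\[
f_a=-s_a(s_a+E_a)+4\min(s_a,r_a)
\]
and $r_a$ counts the $j\in J$ with $j\geq\ell$ and $j\equiv a\pmod\ell$.
Note that $r_a\leq 3$ and $\sum_ar_a=(8n+1-\ell)_+$.

We claim that
\[
f_a\leq\gamma_a+\min(s_a,r_a),\qquad\text{where }
\gamma_a=\begin{cases}\lfloor r_a^2/4\rfloor,&1\leq a\leq n,\\
4r_a,&\text{otherwise}.\end{cases}
\]
Indeed, if $1\leq a\leq n$, then $s_a\leq n_a=r_a$ and $E_a=3-r_a$, so that
$f_a=s_a(r_a-s_a)+s_a$. For the other classes,
$s_a\leq-E_a=n_a\leq r_a+1$. If $s_a\leq r_a$, this gives
\[
f_a\leq s_a(r_a+5-s_a)=4r_a+s_a-(r_a-s_a)(4-s_a),
\]
and if $s_a=r_a+1$, it gives $f_a=4r_a$. This proves the claim.
Consequently (\ref{eq:pole}) is at most
\[
\sum_a\gamma_a+\min\Big(h,\ \sum_ar_a+10n+8-\ell\Big).
\]
This equals $e_\ell$, because $4r-\lfloor r^2/4\rfloor$ takes the values
$0,4,7,10$ for $r=0,1,2,3$.
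\end{proof}

For small $\ell$ we need a different argument, which also exploits
cancellation in the polynomial parts.

\begin{Lem}
\label{lem:small}
For $\ell\leq 2n$ we have $\ord\Delta(u)\geq-e_\ell$, where
\[
e_\ell=\Big\lfloor 28n-\frac{21n^2}{\ell}+\frac{25\ell}{16}\Big\rfloor.
\]
\end{Lem}
\begin{proof}
For $F\in\C[[t]][y]$ let $v_a(F)$ be the least total degree of a term of
$F$, written as a power series in $t$ and $y-\omega^{-a}$. This is a
valuation, and we extend it to quotients. We have $v_a(1-q^jy)=1$ if
$j\equiv a\pmod\ell$, and $v_a(1-q^jy)=0$ otherwise. In particular
$v_a(W)=E_a$. We claim that for $R=fW$ with $f\in\C[y]$,
\begin{equation}
\label{eq:local}
\ord\Lambda(R)\geq\delta-3,\qquad\text{where }\delta=\min_av_a(R).
\end{equation}

Write $R=\Pi+\sum_{j\in J}\beta_j/(1-q^jy)$ with $\Pi\in\C[[t]][y]$. Let
$j\in J$ lie in the class $a$. The numerator
$F=R\prod_{i\in J}(1-q^iy)$ satisfies $v_a(F)\geq\delta+n_a$, and hence
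$\ord F(q^{-j})\geq\delta+n_a$. Since
$\prod_{i\in J\setminus\{j\}}(1-q^{i-j})$ has order $n_a-1$, we find
$\ord\beta_j\geq\delta+1$. It follows that $v_a(\Pi)\geq\delta$ for every
$a$.

Let $\Lambda'$ be the $\C[[t]]$-linear functional on $\C[[t]][y]$ with
$\Lambda'(y^d)=\mu_d$ for $d\geq 1$ and $\Lambda'(1)=-c_1/t$. As
$\Pi(0)+\sum_j\beta_j=R(0)=0$, we have
\[
\Lambda(R)=\Lambda'(\Pi)+\sum_{j\in J}\beta_j\Big(\lambda_j-\frac{c_1}{t}\Big),
\]
and the last sum has order at least $\delta-3$ by (\ref{eq:orders}). To
treat $\Lambda'(\Pi)$, put $\psi(z)=ze^z/(1-e^z)$, so that $\psi(0)=-1$.
For all $d\geq 0$,
\[
\Lambda'(y^d)=\begin{cases}
P(d)\,\omega^de^{dt}/(1-\omega^de^{dt}),&\ell\nmid d,\\
(c_1+c_2d+c_3d^2)\,t^{-1}\psi(dt),&\ell\mid d.
\end{cases}
\]
Thus $\Lambda'=\sum_{k\geq-1}t^k\Lambda_k$, where on each residue class of
$d$ modulo $\ell$ the number $\Lambda_k(y^d)$ is a polynomial in $d$ of
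degree at most $k+3$. This means that $\Lambda_k$ is a linear combination
of derivatives of order at most $k+3$ at the $\ell$-th roots of unity. The
coefficient of $t^m$ in $\Pi$ vanishes at each of these points to order at
least $\delta-m$, so $\Lambda_k$ annihilates it unless $k+m\geq\delta-3$.
This proves (\ref{eq:local}).

We next choose a basis of $\C[y]$ adapted to $W$. Start with $g_0=1$.
Given $g_i$, choose a class $a$ for which $2v_a(g_i)+E_a$ is least, call
this least value $\varepsilon_i$, and put $g_{i+1}=(y-\omega^{-a})g_i$.
The sequence $(\varepsilon_i)$ is nondecreasing, and (\ref{eq:local})
gives
\[
\ord\Lambda(g_ig_kW)\geq\frac{\varepsilon_i+\varepsilon_k}{2}-3.
\]
Since $g_i$ is monic of degree $i$, the minor $\Delta(u)$ is a
$\C$-linear combination of the $h\times h$ minors of the matrix
$(\Lambda(g_ig_kW))_{i<h+8,\,k<h}$. With $h_a=v_a(g_h)$ we obtain
\begin{align*}
\ord\Delta(u)\geq\sum_{i<h}(\varepsilon_i-3)
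&=\sum_ah_a(h_a+E_a-4)\\
&=\sum_a\Big(h_a+\frac{E_a}{2}\Big)^2-\frac14\sum_aE_a^2-28n.
\end{align*}
We have $\sum_ah_a=7n$ and $\sum_aE_a=-4n$, so the first sum in the last
line is at least $25n^2/\ell$. The numbers
\[
E_a=4\,\#\{1\leq j\leq n: j\equiv a\}-\#\{1\leq j\leq 8n: j\equiv a\}
\]
lie in an interval of length $5$. Their variance is therefore at most
$25/4$, that is, $\sum_aE_a^2\leq 16n^2/\ell+25\ell/4$. The lemma follows.
\end{proof}

By (\ref{eq:ring}) and Lemmas \ref{lem:zero}, \ref{lem:large} and
\ref{lem:small}, the rational function
\[
u^{-210n^3}\Delta(u)\prod_{\ell\leq 10n+7}\Phi_\ell(u)^{e_\ell}
\]
has no poles in $\C$. It is the quotient of an integral polynomial by a
monic integral polynomial, so it belongs to $\Z[u]$. Its value at $u=b$ is
therefore a nonzero integer. Now
\[
|\Phi_\ell(b)|=|b|^{\varphi(\ell)}\prod_{d|\ell}|1-b^{-d}|^{\mu(\ell/d)}
=|b|^{\varphi(\ell)+O(1)},
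\]
where $\mu(\cdot)$ is the M\"obius function, and
$\sum_\ell|e_\ell|\ll n^2\log n$. Hence
\begin{equation}
\label{eq:liouville}
\frac{\log|\Delta|}{\log|b|}
\geq 210n^3-\sum_{\ell\leq 10n+7}\varphi(\ell)e_\ell+O(n^2\log n).
\end{equation}
Since $\varphi(\ell)/\ell$ has mean value $6/\pi^2$, partial summation
gives
\[
\sum_{\ell\leq 10n+7}\varphi(\ell)e_\ell
=\Big(\frac{6}{\pi^2}(I_1+I_2-I_3+I_4)+o(1)\Big)n^3.
\]
Here $I_1$ comes from Lemma \ref{lem:small}, and $I_2,I_3,I_4$ come from
the three terms in Lemma \ref{lem:large}:
\begin{align*}
I_1&=\int_0^2\Big(28x-21+\frac{25x^2}{16}\Big)dx=\frac{109}{6},\\
I_2&=\int_2^84x(8-x)\,dx=288,\\
I_3&=\int_0^1\Big(4\int_2^{8-z}x\,dx+3\int_2^{(8-z)/2}x\,dx
+3\int_2^{(8-z)/3}x\,dx\Big)dz\\
&=\frac12\Big(\frac{61}{12}\cdot\frac{169}{3}-40\Big)=\frac{8869}{72},\\
I_4&=\int_2^{11/2}7x\,dx+\int_{11/2}^8x(8-x)\,dx
+\int_{11/2}^{10}x(10-x)\,dx=\frac{4381}{24}.
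\end{align*}
Thus $I_1+I_2-I_3+I_4=13159/36$, and $13159/(6\pi^2)=222.21\ldots$\,. By
(\ref{eq:liouville}) there is an $n_0$, depending only on $b$, such that
\begin{equation}
\label{eq:lower}
|\Delta|\geq|b|^{-12.25\,n^3}\qquad(n\geq n_0).
\end{equation}
As $343/12>28.5$, we may take $n_0$ so large that the bound in Lemma
\ref{lem:upper} is at most $H^{7n}|b|^{-28.5\,n^3}$ for $n\geq n_0$.

Finally, let $n\geq n_0$ be the least integer with $H\leq|b|^{2.3\,n^2}$.
If we had $|\eta|\leq H|b|^{-135n^2}$, then Lemma \ref{lem:upper} would
give
\[
|\Delta|\leq|b|^{(16.1-28.5)n^3}=|b|^{-12.4\,n^3},
\]
contrary to (\ref{eq:lower}). Hence $|\eta|>H|b|^{-135n^2}$. Since
$135/2.3<59$, the minimality of $n$ implies $|b|^{135n^2}\ll H^{59}$, and
so $|\eta|\gg H^{-58}$.
\end{proof}

\end{document}
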